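\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\wt}{\operatorname{wt}}
\DeclareMathOperator*{\res}{Res}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Universality of the Critical Ising Model on Random Maps of Every Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

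\begin{document}

\begin{abstract}
We add an arbitrary weak local interaction to the Ising model on random $4$-regular maps. The interaction may couple any number of spins, depend on the local geometry, and break the spin-flip symmetry. We prove that the critical point survives and that its critical behavior is unchanged. The weighted number of labeled genus $g$ maps with $V$ vertices has the polynomial correction $V^{(7g-10)/3}$ predicted by the KPZ relation, and in the critical window it is described by a scaling function that does not depend on the interaction. The planar model has a third order transition with the Boulatov--Kazakov exponents $-1$, $1/2$, $2$ and $5$. The same method shows that the Painlev\'e I asymptotics of Eulerian maps with a given degree sequence are stable under weak local interactions. The proof converts the perturbed model into a nearest-neighbor model with self-consistent vertex weights, and then finds a normal form for its spectral curve.
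\end{abstract}

\maketitle

\section{Introduction and Main Results}

A \emph{map} is a connected multigraph drawn on a closed oriented surface so that every face is a disc. Its \emph{genus} is that of the surface. It is \emph{Eulerian} when every vertex degree is even, and \emph{labeled} when the vertices of each degree are numbered and one half-edge is singled out at every vertex.

Barhoumi, Gharakhloo and Hayford \cite{BGH} recently counted labeled Eulerian maps of genus $g$ with $V$ vertices and fixed proportions of degrees. Apart from $V!$ and an exponential factor, the answer is asymptotic to $\mc K_gV^{(5g-7)/2}/\Gamma(\frac{5g-1}{2})$, where
\begin{equation}\label{eq:PI}
\mc K_g=-\frac{1}{2\mc K_0}\sum_{j=1}^{g-1}\mc K_j\mc K_{g-j}-(5g-4)(5g-6)\frac{\mc K_1}{\mc K_0}\mc K_{g-1},\qquad g\ge2.
\end{equation}
Neither the exponent nor this recurrence, which comes from the Painlev\'e I equation, depends on the degrees. The same pattern is known for many other solvable families \cite{BC,Gao,BGR}.

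The theory of two-dimensional quantum gravity predicts a much stronger form of universality. When the maps carry a statistical mechanics model, the asymptotics should be determined by the universality class of that model alone, through the KPZ relation \cite{KPZ}. For the critical Ising model, the slope $5/2$ of the exponent should become $7/3$. With nearest-neighbor interactions this can be checked on an exact solution. No such solution is known once a coupling between second neighbors, for example, is added. In this work we prove the prediction for every sufficiently weak local perturbation.

Let $S$ be a nonempty connected set of edges of a map $G$. The \emph{pattern} $G[S]$ consists of the endpoints of $S$, each with all of its half-edges in their cyclic order, joined only by the edges of $S$. The unmatched half-edges are its \emph{legs}. A single vertex with all half-edges unmatched also counts as a pattern. We write $e(Q)$ for the number of edges of a pattern $Q$. A \emph{spin configuration} $s$ assigns $s_i=\pm1$ to each vertex $i$.

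\begin{definition}
An \emph{$\epsilon$-interaction} is a real function $\phi$ on isomorphism classes of pairs $(Q,s)$, where $Q$ is a pattern with $e(Q)\ge1$ and $s$ is a spin configuration on $Q$, such that $|\phi(Q,s)|\le\epsilon^{e(Q)}$. Its energy is
\[
H_\phi(G,s):=\sum_S\phi(G[S],s).
\]
\end{definition}

Summing over labeled $4$-regular maps $G$ of genus $g$ with $V$ vertices, we set
\[
\mc N_g(V;\beta,h):=\sum_G\sum_s\exp\Big(\beta\sum_{\text{edges }ij}s_is_j+h\sum_is_i+H_\phi(G,s)\Big).
\]
Our main result is stated in terms of entire functions $\Psi_g(\tau,\eta)$ that do not depend on $\phi$. They are defined in \eqref{eq:Psi} below.

\begin{theorem}\label{thm:main}
There is an $\epsilon>0$ with the following property. For every $\epsilon$-interaction $\phi$ there exist $\beta_c>0$, positive constants $A,B,c_1,c_2$, and real analytic functions $h_*(\beta)$ and $\Omega(\beta,h)$, defined for $\beta$ near $\beta_c$ and with $\Omega$ affine in $h$, such that for
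\[
\beta=\beta_c+c_1\tau V^{-1/3},\qquad h=h_*(\beta)+c_2\eta V^{-5/6}
\]
and every fixed $g\ge0$,
\begin{equation}\label{eq:main}
\mc N_g(V;\beta,h)=V^{\frac13(7g-10)}\cdot V!\cdot\ee^{V\Omega(\beta,h)}\Big[AB^g\,\Psi_g(\tau,\eta)+\Oo(V^{-1/6})\Big]
\end{equation}
as $V\to\infty$, locally uniformly in $(\tau,\eta)\in\C^2$. Moreover, $\Psi_g(0,0)>0$ for every $g$.
\end{theorem}

We write $h_c=h_*(\beta_c)$. As $\epsilon\to0$, the critical point $(\beta_c,h_c)$ tends to $(\log2,0)$.

\begin{remark}
Let $F$ be any function of the ball of a fixed radius around a vertex and of the spins in that ball. The sum of $\lambda F$ over all vertices is the energy of an $\epsilon$-interaction when $|\lambda|$ is small. This covers second-neighbor couplings of either sign, multi-spin terms of either parity, and weights on short cycles. Some smallness is needed, since strong local interactions can encode other matter systems. We do not estimate $\epsilon$.
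\end{remark}

\begin{remark}
In genus zero,
\begin{equation}\label{eq:Psi0}
\Psi_0(\tau,\eta)=\frac1{2\pi\ii}\int\exp\Big(\nu^3+\frac32\tau\nu^2+\frac{3\eta^2}{2\nu^2}\Big)\dd\nu,
\end{equation}
along a contour from $\ee^{-\pi\ii/3}\infty$ to $\ee^{\pi\ii/3}\infty$ that passes to the right of the origin. In every genus, Theorem \ref{thm:main} shows that at the critical point $(\sum_is_i-V\partial_h\Omega)\,c_2V^{-5/6}$ converges to the law with moment generating function $\Psi_g(0,\eta)/\Psi_g(0,0)$. This law is the same for all $\phi$. For $g=0$ its kurtosis is $3\Gamma(4/3)^2/\Gamma(2/3)\approx1.77$.
\end{remark}

Our second result describes a full neighborhood of the critical point in the thermodynamic limit.

\begin{theorem}\label{thm:exponents}
In the setting of Theorem \ref{thm:main}, the free energy
\[
f(\beta,h):=\lim_{V\to\infty}\frac1V\log\frac{\mc N_0(V;\beta,h)}{V!}
\]
exists. Near $(\beta_c,h_c)$ it is real analytic off the curve $\{h=h_*(\beta),\ \beta\ge\beta_c\}$. With $\mathfrak m:=\partial_hf$, there are positive constants $C_1,\dots,C_4$ such that:
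\begin{enumerate}[(a)]
\item on $h=h_*(\beta)$, we have $f=\Omega$ for $\beta\ge\beta_c$, and $f-\Omega\sim-C_1(\beta_c-\beta)^3$ as $\beta\uparrow\beta_c$;
\item the jump of $\mathfrak m$ across $h=h_*(\beta)$ is asymptotic to $C_2(\beta-\beta_c)^{1/2}$ as $\beta\downarrow\beta_c$;
\item $\partial_h\mathfrak m(\beta,h_*(\beta))\sim C_3(\beta_c-\beta)^{-2}$ as $\beta\uparrow\beta_c$;
\item $\mathfrak m(\beta_c,h)-\mathfrak m(\beta_c,h_c)\sim C_4\operatorname{sgn}(h-h_c)\,|h-h_c|^{1/5}$ as $h\to h_c$.
\end{enumerate}
\end{theorem}

If $\phi$ is invariant under $s\mapsto-s$, then $f$ is even in $h$, and so $h_*\equiv0$.

Without spins, the method extends the theorem of \cite{BGH} to interacting maps. For an interaction $\phi$ that ignores the spins, let $\mc N_g(\mb n;\phi)$ be the sum of $\ee^{H_\phi(G)}$ over labeled genus $g$ maps with $n_{2k}$ vertices of degree $2k$ for $k=1,\dots,p$.

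\begin{theorem}\label{thm:pure}
Let $p\ge2$, and let $\boldsymbol\alpha=(\alpha_2,\dots,\alpha_{2p})$ be a probability vector with $\alpha_{2p}>0$. There is an $\epsilon>0$ such that for every $\epsilon$-interaction $\phi$ that ignores the spins there exist $\lambda_{2k}>0$ and $\mc K_0<0<\mc K_1$ with
\[
\mc N_g(\mb n;\phi)=\frac{\mc K_g}{\Gamma(\frac{5g-1}2)}\cdot V^{\frac12(5g-7)}\cdot V!\cdot\prod_k\lambda_{2k}^{n_{2k}}\,\big[1+\Oo(V^{-1/2})\big]
\]
for every $g\ge0$. Here $\mc K_g$ is given by \eqref{eq:PI}, $V=\sum_kn_{2k}\to\infty$, and $\mb n=\boldsymbol\alpha V+\Oo(1)$ has the same support as $\boldsymbol\alpha$.
\end{theorem}

\subsection{The nearest-neighbor model}
For $\phi=0$, the planar model was solved by Kazakov \cite{Kaz} and Boulatov and Kazakov \cite{BK}, who found the exponents in Theorem \ref{thm:exponents}. Rigorous treatments of this model are given in \cite{BMS,DHL1,Tok}, and of its analogues for triangulations in \cite{BBM,AMS,CT}. The behavior in all genera was predicted in \cite{BDKS}, among other works, and Duits, Hayford and Lee \cite{DHL2} recently established the corresponding critical limit of the matrix integral. All of these works concern nearest-neighbor interactions.

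On the square lattice, weak perturbations of the critical Ising model have been studied by renormalization group methods, beginning with Pinson and Spencer \cite{Sp} and Giuliani, Greenblatt and Mastropietro \cite{GGM}. We know of no earlier result of this kind for a critical model on random maps. Our proof uses no multiscale analysis.

\subsection{Connection with Random Matrix Theory}
The unperturbed model is the two-matrix model with action $\operatorname{Tr}(\mc V_+(M_+)+\mc V_-(M_-)-M_+M_-)$. A local interaction adds mixed words such as $\operatorname{Tr}M_+M_-M_+M_-$, as well as products of traces, and these obstruct the reduction to eigenvalues. General multi-matrix models are understood for small vertex weights \cite{GMS}, but that regime is far from the critical point.

Our first step, Lemma \ref{lem:flip}, removes $M_-$ from the perturbation exactly and at all orders. It is a combinatorial counterpart of the elimination of mixed words by loop equations \cite{St}. What remains is a small multi-trace potential in $M_+$. For one matrix, such potentials generate the stuffed maps of Borot \cite{Bor}, and our decomposition in higher genus is of the kind used in \cite{Bor,BS}. The idea that a small double-trace term does not change the critical exponents goes back to \cite{DDSW}. The remaining difficulty is that the planar equations are highly degenerate at the Ising point, and a generic perturbation of these equations would destroy it. We show in Section \ref{sec:critical} why the perturbations that actually occur do not.

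\subsection{Topological recursion}\label{sec:TR}
We recall the construction of \cite{EO}. A \emph{curve} is a pair $(x,y)$, where $x$ is a rational function of $v$ and $y$ is holomorphic near the zeros of $\dd x$. These zeros are the \emph{ramification points}. The curve is \emph{regular} if they are simple and $\dd y$ does not vanish at them. In that case, let $v\mapsto\bar v$ be the local involution that preserves $x$. Set $\omega_{0,1}=0$, $\omega_{0,2}=\dd v\,\dd v'/(v-v')^2$, and
\begin{multline}\label{eq:TR}
\omega_{g,n+1}(v',\mb v)=\sum_{\dd x=0}\res_v\frac{\int_{\bar v}^v\omega_{0,2}(v',\cdot)}{2(y(v)-y(\bar v))\,\dd x(v)}\Big[\omega_{g-1,n+2}(v,\bar v,\mb v)\\
+\sum_{\substack{g_1+g_2=g\\ \mb v_1\sqcup\mb v_2=\mb v}}\omega_{g_1,|\mb v_1|+1}(v,\mb v_1)\,\omega_{g_2,|\mb v_2|+1}(\bar v,\mb v_2)\Big].
\end{multline}
When $(g,n)$ is \emph{stable}, meaning $2g-2+n>0$, the form $\omega_{g,n}$ is symmetric and rational. Its poles lie at the ramification points and have no residues. We write $\langle\omega_{g,n};f_1,\dots,f_n\rangle$ for the sum of the residues of $f_1(v_1)\cdots f_n(v_n)\,\omega_{g,n}$ at the ramification points, taken in every variable. For a polynomial curve $(X(z),Y(z))$ we put
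\[
\mathsf G_g(X,Y):=\langle\omega_{g,3};z,z,z\rangle.
\]

The critical Ising model is governed by the curve
\begin{equation}\label{eq:limitcurve}
X=z^3-3(\nu+\tau)z,\qquad Y=\tfrac14z^4-(\nu+\tfrac12\tau)z^2+\mu z,
\end{equation}
whose parameters are determined by
\begin{equation}\label{eq:string}
\eta=\mu\nu,\qquad\xi=\nu^3+\tfrac32\tau\nu^2+\tfrac32\mu^2,\qquad\nu\sim\xi^{1/3}\ \text{ as }\xi\to\infty.
\end{equation}
Give $z,\tau,\nu,\mu,\eta,\xi$ the weights $1,2,2,3,5,6$. Then $G_g(\xi,\tau,\eta):=\mathsf G_g(X,Y)$ is homogeneous of weight $-14g-4$, so for large $\xi$ it has a convergent expansion $\sum_{i,j\ge0}G_{g,i,j}\,\tau^i\eta^j\xi^{-(14g+4+2i+5j)/6}$. Integrating over a Hankel contour of large radius, we define
\begin{equation}\label{eq:Psi}
\Psi_g(\tau,\eta):=\frac1{2\pi\ii}\int\ee^\xi G_g(\xi,\tau,\eta)\,\dd\xi=\sum_{i,j\ge0}\frac{G_{g,i,j}\,\tau^i\eta^j}{\Gamma\big(\frac{14g+4+2i+5j}6\big)}.
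\end{equation}
One step of \eqref{eq:TR} gives $G_0=-\sum_{X'=0}1/(X''Y')=\partial\nu/\partial\xi$, which yields \eqref{eq:Psi0}. The invariants of \eqref{eq:limitcurve} are known to form the formal tau function of the $(3,4)$ string equation \cite{BBE}. That equation therefore plays the role in Theorem \ref{thm:main} that Painlev\'e I plays in \eqref{eq:PI}, although our proofs do not use it.

\subsection{Outline}
Section \ref{sec:blocks} contains the combinatorial reduction. In Section \ref{sec:curve} we construct the spectral curve of the perturbed model and express the generating functions of all genera through it. Theorem \ref{thm:pure} is proved in Section \ref{sec:pure}. Section \ref{sec:critical} gives a normal form at the Ising critical point, from which we deduce Theorems \ref{thm:main} and \ref{thm:exponents} in Section \ref{sec:proofs}. The calculations for $\phi=0$ are collected in Appendix \ref{app}.

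\section{The Perturbation as a Gas of Blocks}\label{sec:blocks}

\subsection{Generating functions}
To treat all three theorems together, we allow the degrees $2,4,\dots,2p$. A vertex of degree $d$ and spin $+$ has weight $t_d$. A vertex of spin $-$ must have degree $4$, and has weight $t_-$. An edge has weight $a/(a^2-1)$ if its two spins agree and $1/(a^2-1)$ otherwise. Let $\wt(G,s)$ be the product of these weights, and put
\[
\mc F_g:=\sum_{G\text{ of genus }g}\frac1{|\operatorname{Aut}G|}\sum_s\wt(G,s)\,\ee^{H_\phi(G,s)}.
\]
The \emph{Ising family} is given by $p=2$, $a=\ee^{2\beta}$, $t_2=0$, $t_4=t\ee^h$ and $t_-=t\ee^{-h}$. For this family,
\begin{equation}\label{eq:N-ising}
\mc N_g(V;\beta,h)=4^V\,V!\,(\ee^{3\beta}-\ee^{-\beta})^{2V}\,[t^V]\mc F_g.
\end{equation}
The \emph{pure family} is given by $t_-=0$ and $a=(1+\sqrt5)/2$, so that all edges have weight $1$. With $\mb t=(t_2,\dots,t_{2p})$,
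\begin{equation}\label{eq:N-pure}
\mc N_g(\mb n;\phi)=\prod_k(2k)^{n_{2k}}n_{2k}!\cdot[\mb t^{\mb n}]\mc F_g.
\end{equation}

Let $D$ be the operator that multiplies the contribution of each map by its number of vertices. Thus $D^3\mc F_g$ counts maps with three numbered \emph{marks} placed on vertices. Throughout, the parameters lie in a bounded complex domain with $|a|>3/2$, and $C$ denotes constants that depend only on this domain and on $p$. We put $\epsilon'=\epsilon^{1/21}$.

By \cite{BC}, there are at most $C_g13^e$ rooted maps of genus $g$ with $e$ edges. Hence there are at most $C_gC^e$ patterns of genus $g$ with $e$ edges. It also follows that all our combinatorial sums converge absolutely when the vertex weights are smaller than a constant independent of $g$ and $\phi$.

\subsection{Flipping the spins under the perturbation}
A \emph{configuration} on a marked map $G$ is a pair $(s,K)$, where $K$ is a set of edges, such that all marked vertices and all endpoints of $K$ have spin $+$. Its \emph{blocks} are the patterns $G[S]$ for the connected components $S$ of $K$, together with the vertices of spin $+$ that $K$ does not touch. Blocks retain their marks.

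\begin{lemma}\label{lem:flip}
There are weights $w(Q)$, holomorphic in the parameters, such that for every map $G$ with at most three marks,
\begin{equation}\label{eq:flip}
\sum_s\wt(G,s)\,\ee^{H_\phi(G,s)}=\sum_{(s,K)}t_-^{\#\{i:\,s_i=-1\}}\prod_{e\notin K}\wt(e)\prod_{\text{blocks }Q}w(Q).
\end{equation}
Let $w^0$ denote these weights for $\phi=0$. An unmarked single vertex of degree $d$ has $w=w^0=t_d$. Otherwise $w^0$ vanishes, except on finitely many marked patterns. Finally, $w=w^0$ when $e(Q)=0$, and
\begin{equation}\label{eq:wbound}
|w(Q)-w^0(Q)|\le(C\epsilon')^{e(Q)}\qquad\text{when }e(Q)\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Write $\ee^{H_\phi}=\prod_S(1+f_S)$, where $|f_S|\le(2\epsilon)^{|S|}$. Expand the product, and collect terms according to the union $I$ of the sets $S$ that occur. This gives $\ee^{H_\phi}=\sum_I\varphi(I,s)$, where $\varphi(I,s)$ is a product over the components of $I$ and involves only the spins on $I$. At most $C_0^j$ connected sets of $j$ edges contain a given edge, with $C_0=C_0(p)$. Since the sizes of sets that cover $I$ add up to at least $|I|$,
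\[
|\varphi(I,s)|\le(4C_0\epsilon)^{|I|}\prod_{S\subseteq I}\big(1+(2C_0)^{-|S|}\big)\le(4\ee C_0\epsilon)^{|I|}.
\]

Given $s$ and $I$, let $L$ be the set of vertices of spin $-$ that are marked or touched by $I$. Let $s'$ be obtained by flipping the spins in $L$. For an edge touching $L$, the ratio of its weight under $s$ to its weight under $s'$ is
\begin{itemize}
\item $a$, if its other end has spin $-$ in $s'$;
\item $a^{-1}=a\cdot a^{-2}$, if its other end has spin $+$ in $s$;
\item $1=a^2\cdot a^{-2}$, if both ends lie in $L$.
\end{itemize}
The product of all these ratios is therefore
\[
a^{4|L|}\sum_J(a^{-2}-1)^{|J|},
\]
where $J$ runs over the sets of edges that touch $L$ and have both ends of spin $+$ in $s'$. Put $K=I\cup J$. Then $(s',K)$ is a configuration, and for fixed $(s',K)$ the sum over $(I,L,J)$ factors over the blocks. This proves \eqref{eq:flip} with
\[
w(Q)=\Big(\frac a{a^2-1}\Big)^{e(Q)}\sum_{I,L,J}\varphi(I,s^L)\,(a^4t_-)^{|L|}\,(a^{-2}-1)^{|J|}\prod_{i\in Q\setminus L}t_{\deg i}.
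\]
Here $I\cup J$ is the edge set of $Q$, the vertices of $L$ have degree $4$ and are marked or touched by $I$, every edge of $J$ touches $L$, and $s^L$ equals $-1$ exactly on $L$.

The terms with $I=\emptyset$ make up $w^0$. In these terms $L$ consists of marked vertices, so $e(Q)\le12$, and $e(Q)=0$ if $Q$ is unmarked. In every other term,
\[
e(Q)\le|I|+4|L|\le9|I|+12\le21|I|.
\]
There are at most $2^{3e(Q)+1}$ terms, and \eqref{eq:wbound} follows.
\end{proof}

\subsection{Blocks and cores}
View a block as a ribbon graph. A boundary component that carries at least one leg is called a \emph{hole}, and its \emph{degree} is the number of these legs. In a configuration, replace each block by one new vertex of spin $+$ for each of its holes, carrying the legs of that hole in their cyclic order. The connected components of the result are the \emph{cores}. A core is a map with spins whose $+$ vertices have arbitrary degrees, and it carries only nearest-neighbor weights.

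Conversely, we recover the configuration by gluing each hole to the corresponding $+$ vertex, and every connected gluing of blocks and cores is allowed. The \emph{incidence graph} has the blocks and cores as its nodes and one link for each hole. The faces of $G$ are the faces of the cores together with the legless boundary components of the blocks. Euler's formula therefore gives
\begin{equation}\label{eq:euler}
2g-2=\sum_{\text{nodes }N}(2g_N-2+\deg N),
\end{equation}
where $g_N$ is the genus of $N$.

\section{The Spectral Curve of the Perturbed Model}\label{sec:curve}

\subsection{Enumeration of cores}
Let $q=(q_2,q_4,\dots)$. We write $W^{(g)}_{d_1,\dots,d_n}$ for the generating function of cores of genus $g$ with $n$ distinct numbered $+$ vertices of degrees $d_1,\dots,d_n\ge1$. Each of these has weight $1$ and a distinguished half-edge. Every other $+$ vertex has an even degree $d$ and weight $q_d$. Edges and $-$ vertices are weighted as before.

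For a Laurent series in $v$, let $(\cdot)_+$ and $(\cdot)_-$ denote its parts with positive and negative powers. Put
\begin{equation}\label{eq:xy}
\Pi(x)=ax-\sum_dq_dx^{d-1},\qquad x(v)=v+\frac{x_1}v+\frac{x_3}{v^3},\qquad y(v)=\frac Rv+\Pi(x(v))_+,
\end{equation}
and consider the equations
\begin{equation}\label{eq:planar}
(x-ay+t_-y^3)_-=0,\qquad[v^{-1}]\big(\Pi(x)-y\big)=1.
\end{equation}
These are three scalar equations for $(x_1,x_3,R)$. At $q=0$, $t_-=0$ they have the nondegenerate solution $(a,0,1)/(a^2-1)$. We use the solution of the nearest-neighbor model in the following form.

\begin{theorem}[\cite{CEO}, {\cite[Chapter 8]{Ey}}]\label{thm:2MM}
Let $q$ be finitely supported, let $q$ and $t_-$ be small, and let $(x_1,x_3,R)$ be the solution of \eqref{eq:planar} near the one above. Then
\begin{equation}\label{eq:W01}
W^{(0)}_d=-\frac1{2\pi\ii}\oint x^dy\,\dd x,\qquad W^{(0)}_{d,d'}=\frac1{2\pi\ii}\oint x^d\,\dd(x^{d'})_+.
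\end{equation}
For stable $(g,n)$,
\begin{equation}\label{eq:Wgn}
W^{(g)}_{d_1,\dots,d_n}=\big\langle\omega_{g,n};(x^{d_1})_+,\dots,(x^{d_n})_+\big\rangle,
\end{equation}
where $\omega_{g,n}$ is computed from the curve $(x,-y)$.
\end{theorem}

Formula \eqref{eq:Wgn} is the coefficient form of the usual statement that $\omega_{g,n}$ expands at $v=\infty$ as $\sum W^{(g)}_{d_1,\dots,d_n}\prod_jx(v_j)^{-d_j-1}\dd x(v_j)$.

Fix a large bounded domain $\mc D$ for the variables $(\mb t,t_-,a,x_1,x_3,R)$, now regarded as independent. Choose $r_0$ so that the zeros of $x'$ lie in $|v|<r_0/2$. Choose a large $M$ that bounds $|x|$ on the annulus $r_0\le|v|\le2r_0$. We use the norms
\[
\|q\|=\sum_d|q_d|M^d,\qquad\|W\|_*=\sup_d|W_d|M^{-d}.
\]
If $\|q\|$ is bounded, then $y$ is holomorphic in $0<|v|<2r_0$, and $(x^d)_+=\Oo(M^d)$ in $|v|\le r_0$. The right sides of \eqref{eq:W01} are then $\Oo(M^d)$ and $\Oo(M^{d+d'})$ on all of $\mc D$. By truncation, Theorem \ref{thm:2MM} extends to all $q$ of small norm.

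\subsection{The planar equations}
If we cut a link that disconnects the incidence graph, we call the piece that contains the block of this link a \emph{branch}. A branch has one free hole, whose degree is even because all vertices of $G$ have even degree. From now on, $q_d$ is the total weight of unmarked branches of genus $0$ whose free hole has degree $d$ and a distinguished leg. Removing the first block of a branch gives
\begin{equation}\label{eq:fixed}
q=U(W^{(0)}),\qquad U_d(W):=\sum_Qw(Q)\prod_{\text{other holes}}W_{\deg(\text{hole})},
\end{equation}
where $Q$ runs over unmarked planar patterns with a distinguished leg in a hole of degree $d$.

A pattern with $e$ edges has at most $2p(e+1)$ legs. So by Lemma \ref{lem:flip}, $\|U(W)-\mb t\|=\Oo(\epsilon')$ when $\|W\|_*$ is bounded. By Cauchy's estimates, the first derivatives of $U(W)-\mb t$ obey the same bound. Substitute the first formula of \eqref{eq:W01}, which is affine in $q$, into \eqref{eq:fixed}. For small $\epsilon$ the result is a contraction on the ball $\|q-\mb t\|\le1$. Its fixed point is a holomorphic function on $\mc D$, and $q=\mb t+\Oo(\epsilon')$.

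\begin{definition}
Let $\mc M\subseteq\mc D$ be the set defined by \eqref{eq:planar} with this function $q$. The \emph{physical branch} is the part of $\mc M$ obtained by analytic continuation of the combinatorial solution from small vertex weights.
\end{definition}

Thus $\mc M$ is cut out by three holomorphic equations that are $\Oo(\epsilon')$-close to the polynomial equations for $\phi=0$. The next lemma records the structure that the perturbation preserves. Primes denote $\partial_v$.

\begin{lemma}\label{lem:variation}
On a complex manifold contained in $\mc M$, let $\dd$ be the differential at fixed $a$ and $v$, and put $\Theta:=x'\,\dd y-y'\,\dd x$. Then
\begin{equation}\label{eq:Theta}
\Theta=\partial_v\Big[\frac{\dd t_-}4(y^4)_--\sum_d\frac{\dd q_d}d(x^d)_+\Big].
\end{equation}
Moreover, $\dd q-\dd\mb t$ is a linear combination of $\dd t_2,\dots,\dd t_{2p},\dd t_-$ whose coefficients are holomorphic on $\mc D$ and have norm $\Oo(\epsilon')$.
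\end{lemma}

\begin{proof}
By \eqref{eq:xy} and \eqref{eq:planar}, $y=\Pi(x)-v^{-1}+r$, where $r$ contains only powers $v^{j}$ with $j\le-3$. Hence $\Theta+\sum_dx'x^{d-1}\dd q_d$ contains only such powers. This determines the coefficients of $v^j$ in $\Theta$ for $j\ge-1$. Similarly, $x=ay-t_-y^3+\Oo(v)$ gives $\Theta=y'y^3\,\dd t_-+\Oo(v^{-1})$ as $v\to0$. This determines the remaining coefficients and proves \eqref{eq:Theta}.

Integration by parts in \eqref{eq:W01} gives $\dd W^{(0)}_d=-\frac1{2\pi\ii}\oint x^d\,\Theta\,\dd v$. By \eqref{eq:Theta}, $\dd W^{(0)}$ is therefore a bounded linear function of $(\dd q,\dd t_-)$, with coefficients holomorphic on $\mc D$. Insert this into the differential of \eqref{eq:fixed}. Since $\partial U/\partial W=\Oo(\epsilon')$, we can solve for $\dd q$ by a Neumann series.
\end{proof}

\subsection{Higher genus}
We call an array $T_{d_1,\dots,d_n}$ \emph{tame} if its entries are holomorphic on $\mc D$ and $\sum|T_{d_1,\dots,d_n}|M^{d_1+\dots+d_n}$ converges uniformly and is bounded there.

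\begin{proposition}\label{prop:schemes}
For $\epsilon$ small enough, independently of $g$, we have for small vertex weights
\begin{equation}\label{eq:schemes}
D^3\mc F_g=\sum_{d_1,d_2,d_3\text{ even}}\Lambda_{d_1}\Lambda_{d_2}\Lambda_{d_3}W^{(g)}_{d_1,d_2,d_3}+\mc R_g.
\end{equation}
The array $\Lambda$ is tame, does not depend on $g$, and differs by $\Oo(\epsilon')$ from its value for $\phi=0$. The remainder $\mc R_g$ is a finite sum of terms, each obtained by contracting a tame array with a product, possibly empty, of core generating functions of stable types $(g_j,n_j)$. In each term, the numbers $\chi=\sum_j(2g_j-2+n_j)$ and $n=\sum_jn_j$ satisfy
\begin{equation}\label{eq:subleading}
\chi\le2g,\qquad\text{or}\qquad\chi=2g+1\ \text{ and }\ n\ge5.
\end{equation}
Furthermore, $D^2\mc F_0$ is the restriction to the physical branch of a holomorphic function on $\mc D$ that is bounded uniformly in $\phi$.
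\end{proposition}

\begin{proof}
In the incidence graph of a configuration with three marks, repeatedly delete the unmarked nodes of genus $0$ and degree $1$. Summing over the deleted parts gives the weight $q_d$ to each freed vertex of a remaining core, and the weight $W^{(0)}_d$ to each freed hole of a remaining block.

For a remaining node $N$, let $n_N$ count its remaining links and its marks, and put $\chi_N=2g_N-2+n_N\ge0$. A deletion does not change the sum in \eqref{eq:euler}, so $\sum_N\chi_N=2g+1$. Call $N$ stable if $\chi_N>0$. The other nodes have $g_N=0$ and $n_N=2$. They form chains that join stable nodes to stable nodes or end in a marked block. If we forget the lengths of these chains, only finitely many shapes are possible. Each shape contributes, up to its symmetry factor, the sum over the degrees of the links of the product of the node weights, with a factor $1/d$ for each link of degree $d$.

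By \eqref{eq:wbound}, the blocks with a given genus, given marks and a given number of links sum to a tame array once $C\epsilon'<1$. An unmarked planar block with two links has at least one edge, so its array has size $\Oo(\epsilon')$. In a chain these blocks alternate with the factors $W^{(0)}_{d,d'}=\Oo(M^{d+d'})$. The sum over the length of a chain therefore converges geometrically. Hence each shape contributes a tame array contracted with the generating functions of its stable cores.

If some block is stable, then the stable cores have $\chi\le2g$. Otherwise $\chi=2g+1$, each mark lies at the end of its own chain, and $n=3+2k$, where $k$ is the number of chains between stable nodes. If $k=0$, there is a single core with three chains attached to it. This is the first term of \eqref{eq:schemes}, with $d\Lambda_d$ equal to the total weight of planar branches with one mark whose free hole has degree $d$ and a distinguished leg.

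With two marks and $g=0$ there are no stable nodes. What remains after the deletions is one block or one chain, which proves the last claim.
\end{proof}

In particular, $D^3\mc F_g$ continues holomorphically along the physical branch for as long as the curve is regular. In the Ising family we also require $x_3\ne0$, so that no ramification point runs into $v=0$.

\subsection{Degeneration at a cusp}
Let $(X,Y)$ be a regular polynomial curve with $\deg X=\ell\ge2$. Consider a family of curves $(x,y)$ that depends holomorphically on $\delta$. We say that it has a \emph{cusp of type} $(X,Y)$ if there is a local coordinate $\zeta$, holomorphic in $\delta$, such that at $\zeta=\delta z$,
\begin{equation}\label{eq:cusp}
x=x_0+c\,\delta^\ell\big(X(z)+\Oo(\delta)\big),\qquad y=y_0+k_0x+c'\delta^{\ell+1}\big(Y(z)+\Oo(\delta)\big).
\end{equation}
Here $cc'\ne0$, and $x_0,y_0,k_0$ may depend on $\delta$. Further holomorphic parameters are allowed everywhere. The following is a version of the singular limit theorem of \cite[Section 8]{EO}.

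\begin{lemma}\label{lem:cusp}
Suppose that, as $\delta\to0$, all ramification points tend to cusps of type $(X,Y)$. Let $f_1,\dots,f_n$ be holomorphic on a fixed neighborhood of the cusps, and holomorphic in $\delta$. Then for stable $(g,n)$,
\[
\delta^{(2\ell+1)(2g-2+n)-n}\langle\omega_{g,n};f_1,\dots,f_n\rangle
\]
is holomorphic at $\delta=0$ and is $\Oo(\prod_j\sup|f_j|)$. For $n=3$, its value at $\delta=0$ is
\[
\mathsf G_g(X,Y)\sum_{\text{cusps}}(cc')^{-1-2g}\prod_{j=1}^3\partial_\zeta f_j\big|_{\zeta=0}.
\]
For $n=3$ the same conclusion holds if there are additional ramification points that stay regular.
\end{lemma}

\begin{proof}
Use the coordinate $z$ near each cusp, and let $z_i$ be the ramification points. The form $\omega_{g,n}$ is a finite linear combination of products of the forms
\[
\theta_{i,j}(v)=\res_{z=z_i}(z-z_i)^{-j}\,\omega_{0,2}(v,v(z)),\qquad j\ge1.
\]
By induction on \eqref{eq:TR}, its coefficients are polynomials in $1/x_{zz}(z_i)$, in $1/y_z(z_i)$, and in finitely many Taylor coefficients at the points $z_i$ of $x$, of $y$ and of the regular part of $\omega_{0,2}$.

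The recursion is unchanged when an affine function of $x$ is added to $y$. Each of its $2g-2+n$ steps contributes a factor $(cc'\delta^{2\ell+1})^{-1}$. Once these factors are removed, all the data are holomorphic at $\delta=0$. There $\omega_{0,2}$ becomes $\dd z\,\dd z'/(z-z')^2$ within one cusp and $0$ between different cusps. So the coefficients become those of disjoint copies of $(X,Y)$. Finally,
\[
\langle\theta_{i,j};f\rangle=\frac{\delta^j}{(j-1)!}\,\partial_\zeta^jf\big|_{\zeta=\delta z_i}.
\]
Each variable thus gives at least one factor $\delta$, and only $j=1$ contributes at leading order. This proves the first two claims.

At an additional regular point we use an unscaled coordinate. A term with a residue at such a point lacks at least one factor $\delta^{-(2\ell+1)}$, and it loses at most $n$ factors $\delta$ in the pairing. It is negligible when $n=3<2\ell+1$.
\end{proof}

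\begin{corollary}\label{cor:cusp}
Suppose that, along the physical branch, all ramification points of $(x,-y)$ tend to two cusps of type $(X,Y)$ that are exchanged by $v\mapsto-v$. Then $\delta^{(2\ell+1)(2g+1)-3}D^3\mc F_g$ is holomorphic at $\delta=0$, with value $AB^g\,\mathsf G_g(X,Y)$, where
\begin{equation}\label{eq:AB}
A=\frac2{cc'}\Big(\sum_d\Lambda_d\,\partial_\zeta(x^d)_+\big|_{\zeta=0}\Big)^3,\qquad B=(cc')^{-2}.
\end{equation}
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:cusp} to \eqref{eq:Wgn} and \eqref{eq:schemes}. Since $x$ and $y$ are odd, the two cusps contribute equally to the first term of \eqref{eq:schemes}. A term of $\mc R_g$ has a pole of order at most $(2\ell+1)\chi-n$. By \eqref{eq:subleading}, this is at most $(2\ell+1)(2g+1)-5$.
\end{proof}

\section{Proof of Theorem \ref{thm:pure}}\label{sec:pure}

We work in the pure family and keep only the variables $t_{2k}$ with $\alpha_{2k}>0$. Equations \eqref{eq:planar} give $x_3=0$ and $R=x_1/a$. For $\sigma=x_1$ they reduce to
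\[
P(\sigma):=\sigma-\sum_k\binom{2k-1}kq_{2k}\sigma^k=1.
\]

\emph{The case $\phi=0$.} Here $q=\mb t$, and up to the sign of $\mb t$ this is the equation studied in \cite{BGH}. We recall its properties. With $\varrho=\sqrt{x^2-4\sigma}$, the odd part of $y$ at a ramification point is $\frac12P'(\sigma)\varrho+\frac1{12}P''(\sigma)\varrho^3+\Oo(\varrho^5)$; see \cite[Appendix C]{BGH}. Put $\mathfrak e=\sum_kk\alpha_{2k}$ and
\[
t^0_{2k}=\frac{\alpha_{2k}}{\binom{2k-1}k\mathfrak e}\Big(\frac{\mathfrak e-1}{\mathfrak e}\Big)^{k-1}.
\]
At $\mb t^0$ we have $\sigma=\mathfrak e/(\mathfrak e-1)$, $P'=0$ and $P''<0$. The series $\sigma(\mb t)$ has positive coefficients. So at every other point of the closed polydisc $|t_{2k}|\le t^0_{2k}$ we have $|1-P'|<1$, the solution is nondegenerate, and the curve is regular.

Write $\mb t=t\mb s$, with $s_{2p}=t^0_{2p}$ fixed. For $\mb s$ near $\mb t^0$, the variable $t$ is a holomorphic function of $\sigma$ with a nondegenerate critical point $\sigma_c(\mb s)$ and critical value $t_c(\mb s)$. As a function of the free variables $\log s_{2k}$, the function $-\log t_c$ has gradient $(\alpha_{2k})_{k<p}$ at $\mb t^0$. Its Legendre transform is $\sum_k\alpha_{2k}\log t^0_{2k}$, whose Hessian on the simplex is
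\[
\sum_k\frac{(\dd\alpha_{2k})^2}{\alpha_{2k}}+\frac{(\dd\mathfrak e)^2}{\mathfrak e(\mathfrak e-1)}.
\]
Hence the Hessian of $-\log t_c$ is positive definite.

\emph{The perturbed model.} For small $\epsilon$, the functions $\sigma_c$ and $t_c$ persist, and there is a real point $\mb s^*$ near $\mb t^0$ with the same gradient and a positive definite Hessian. Outside a small neighborhood of $\mb t^0$, compactness shows that the physical branch remains holomorphic, with a regular curve, on a fixed neighborhood of the closed polydisc.

Now evaluate $\Theta$ at $v=\sqrt\sigma$, with $\mb s$ fixed. By definition it equals $-y'(\sqrt\sigma)\,\dd\sigma/\sqrt\sigma$. By Lemma \ref{lem:variation} it is a holomorphic multiple of $\dd t$. This multiple does not vanish, because for $\phi=0$ it is a sum of negative terms. So $y'(\sqrt\sigma)$ is a nonvanishing multiple of $\dd t/\dd\sigma$, and it has a simple zero exactly at $\sigma_c$. The cubic term in the odd part of $y$ stays nonzero. With $\delta^2=\sigma_c-\sigma$, the curve therefore has two cusps of type $(z^2,z^3-3z)$.

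Put $\gamma_g=\mathsf G_g(z^2,z^3-3z)$. Since $D^3\mc F_g$ is single-valued in $\sigma$ near $\sigma_c$, Corollary \ref{cor:cusp} gives
\[
D^3\mc F_g=\Big(1-\frac t{t_c}\Big)^{-\frac{5g+1}2}\Big[A(\mb s)B(\mb s)^g\gamma_g+\Oo\big(|t-t_c|^{1/2}\big)\Big],
\]
with $A$ and $B$ holomorphic, and real at $\mb s^*$. Here $B(\mb s^*)>0$. Also $A\ne0$ by \eqref{eq:AB}, because $\Lambda_d=t_d/d$ for $\phi=0$.

We extract $[t^V]$ for $s_{2k}=s^*_{2k}\ee^{\ii\vartheta_k}$. When $\vartheta$ is outside a small neighborhood of $0$, the radius of convergence exceeds $t_c(\mb s^*)$ by a fixed amount, and the contribution is exponentially small. Inside this neighborhood, the transfer theorem \cite[Chapter VI]{FS} applies uniformly. Laplace's method in the $j$ angles $\vartheta_k$ then gives a factor $V^{-j/2}$, which cancels the factor $V^{j/2}$ in Stirling's formula for $\prod_kn_{2k}!/V!$. By \eqref{eq:N-pure},
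\begin{equation}\label{eq:pure-final}
\mc N_g(\mb n;\phi)=V^{\frac12(5g-7)}\,V!\prod_k\lambda_{2k}^{n_{2k}}\Big[\frac{A_*B_*^g\,\gamma_g}{\Gamma(\frac{5g+1}2)}+\Oo(V^{-1/2})\Big],
\end{equation}
where $A_*\ne0$, $B_*>0$ and $\lambda_{2k}=2k\alpha_{2k}/(t_c(\mb s^*)s^*_{2k})$.

For $4$-regular maps with $\phi=0$, Theorem \ref{thm:pure} is known \cite{BGM,BGH}. Comparing it with \eqref{eq:pure-final} shows that $\gamma_g\Gamma(\frac{5g-1}2)/\Gamma(\frac{5g+1}2)$ solves \eqref{eq:PI}, because \eqref{eq:PI} is invariant under $\mc K_g\mapsto AB^g\mc K_g$. The recurrence with $\mc K_0<0<\mc K_1$ gives $\mc K_g>0$ for $g\ge1$, so the comparison also shows that
\begin{equation}\label{eq:gamma}
\gamma_g\ne0\quad\text{for all }g\ge0.
\end{equation}
Theorem \ref{thm:pure} now follows from \eqref{eq:pure-final}. The signs of $\mc K_0$ and $\mc K_1$ are forced by $\mc N_g>0$. \qed

\section{Geometry of the Critical Point}\label{sec:critical}

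From now on we restrict $\mc M$ to the Ising family. The first lemma below describes the unperturbed branch. It is proved in Appendix \ref{app}, as is Lemma \ref{lem:local}.

\begin{lemma}\label{lem:global}
Let $\phi=0$, $a=4$, $h=0$ and $t_c=10/9$.
\begin{enumerate}[(a)]
\item The physical branch extends to every $t\ne t_c$ with $|t|\le t_c$, as a solution of \eqref{eq:planar} with nonzero Jacobian. If also $t\ne0$, then $x_3\ne0$ and the curve is regular.
\item As $t\uparrow t_c$, the branch tends to a point $o$ at which $x'$ has double zeros at $\pm v_0$, where $v_0=\sqrt{3/10}$. Moreover, $D^3\mc F_0$ has exact order $(t_c-t)^{-2/3}$.
\end{enumerate}
\end{lemma}

By the theorem of Chester, Friedman and Ursell \cite{CFU}, there is a local coordinate $\zeta$ near $v_0$, holomorphic in $(v,x_1,x_3)$ and real for real arguments, in which
\begin{equation}\label{eq:CFU}
x=x_0+\zeta^3-3u\zeta.
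\end{equation}
Division by $\zeta^2-u$ defines holomorphic functions $b_0,b_1,k_0,k_1,\dots$ near $o$ through
\begin{equation}\label{eq:slope}
\psi:=\frac{y_\zeta}{x_\zeta}=\frac{b_0+b_1\zeta}{\zeta^2-u}+\sum_{j\ge0}k_j\zeta^j.
\end{equation}
The ratio $\Theta/x'$ is the variation of $y$ at fixed $x$, so it does not depend on the coordinate. With $\dd$ now taken at fixed $a$ and $\zeta$, we therefore have
\[
\widetilde\Theta:=x_\zeta\,\dd y-y_\zeta\,\dd x=\Theta\,\frac{\partial v}{\partial\zeta}.
\]
Let $\Theta_0+\Theta_1\zeta$ be the remainder of $\widetilde\Theta$ modulo $\zeta^2-u$. By Lemma \ref{lem:variation}, $\widetilde\Theta$, $\Theta_0$ and $\Theta_1$ are linear combinations of $\dd t$ and $\dd h$ with holomorphic coefficients.

\begin{lemma}\label{lem:local}
Let $\phi=0$.
\begin{enumerate}[(a)]
\item At $o$, the equations \eqref{eq:planar} have independent differentials in $(t,a,h,x_1,x_3,R)$. Also $u=b_0=b_1=0$ and $k_1<0$ there.
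\item Both $(u,b_0,b_1)$ and $(a,b_0,b_1)$ are local coordinates on $\mc M$ at $o$. Along $b_0=b_1=0$, the derivative of $u$ with respect to $a$ is positive.
\item The branch of Lemma \ref{lem:global} reaches $o$ tangentially to $b_0=0$, with $u>0$.
\item With their coefficients evaluated at $o$, the forms $\Theta_0$ and $\Theta_1$ are $-\kappa_1\,\dd t$ and $-\kappa_2\,\dd h+\kappa_3\,\dd t$, where $\kappa_1,\kappa_2>0$.
\end{enumerate}
\end{lemma}

Recall that $\tau,\nu,\mu$ have weights $2,2,3$. We give $\dd\nu$ and $\dd\mu$ the weights $2$ and $3$, and $\zeta$ the weight $1$. We write $\Oo_j$ for a holomorphic function or form whose Taylor series contains only terms of weight at least $j$.

\begin{proposition}\label{prop:normal}
For small $\epsilon$ there are real analytic coordinates $(\tau,\mu,\nu)$ on $\mc M$, centered at a real point near $o$, with the following properties.
\begin{enumerate}[(a)]
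\item There are constants $\beta_c$ and $c_1,c_2>0$, and real analytic functions $h_*(\beta)$ and $T(\beta,h)$ with $\log T$ affine in $h$, such that
\begin{equation}\label{eq:fields}
\beta=\beta_c+c_1\tau,\qquad h=h_*(\beta)+c_2\eta,\qquad t=T(\beta,h)\,\ee^{-\xi},
\end{equation}
where
\begin{equation}\label{eq:normal}
\eta=\mu\nu,\qquad\xi=\nu^3+\tfrac32\tau\nu^2+\tfrac32\mu^2+\Oo_7,
\end{equation}
and $\xi$ lies in the ideal $(\mu,\nu)^2$.
\item At the point $(\delta^2\tau,\delta^3\mu,\delta^2\nu)$, the curve $(x,-y)$ has the form \eqref{eq:cusp} near $\pm v_0$, with $(X,Y)$ given by \eqref{eq:limitcurve}, and with real constants $c,c'$ that do not depend on $(\tau,\mu,\nu)$.
\end{enumerate}
All of these objects are holomorphic on neighborhoods independent of $\phi$, and they converge uniformly to those for $\phi=0$ as $\epsilon\to0$.
\end{proposition}

\begin{proof}
\emph{Step 1: coordinates.} By Lemma \ref{lem:local} and the implicit function theorem, $\mc M$ is a three-dimensional manifold near $o$, and both triples in Lemma \ref{lem:local}(b) remain coordinates. Take the center to be the unique point where $u=b_0=b_1=0$. It is real, since all equations commute with complex conjugation. Let $\beta_c$ and $\kappa<0$ be the values of $\beta$ and $k_1$ there, and put
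\[
\mu=b_0/\kappa,\qquad\nu=-b_1/\kappa,\qquad\tau=(\beta-\beta_c)/c_1.
\]
We choose $c_1>0$ so that $u=\tau+\Oo(\tau^2)$ on the line $\mc C=\{\mu=\nu=0\}$.

\emph{Step 2: two linear relations.} Recall that $\dd$ is taken at fixed $\tau$. We have $\dd x=\dd x_0-3\zeta\,\dd u$, and $y_\zeta\equiv3\kappa(\mu-\nu\zeta)$ modulo $\zeta^2-u$. Therefore
\begin{equation}\label{eq:Theta01}
\Theta_0=-3\kappa(\mu\,\dd x_0+3u\nu\,\dd u),\qquad\Theta_1=3\kappa(\nu\,\dd x_0+3\mu\,\dd u).
\end{equation}
The differential of any holomorphic function is $\Oo_2$, so both forms are $\Oo_4$. By Lemmas \ref{lem:variation} and \ref{lem:local}(d), $\dd t$ and $\dd h$ are holomorphic combinations of $\Theta_0$ and $\Theta_1$. So they too are $\Oo_4$. It follows that every Laurent coefficient of
\[
\partial_\zeta\big(\widetilde\Theta/x_\zeta\big)=x_\zeta\,\dd\psi-\psi_\zeta\,\dd x
\]
on a small fixed circle around $\zeta=0$ is $\Oo_4$. On this circle $\psi=\sum_jk_j\zeta^j+b_1\zeta^{-1}+b_0\zeta^{-2}+\cdots$. The coefficients of $\zeta^0$ and $\zeta^1$ give
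\[
3\,\dd b_0-k_1\,\dd x_0-3u\,\dd k_0=\Oo_4,\qquad3\,\dd b_1+3k_1\,\dd u-2k_2\,\dd x_0-3u\,\dd k_1=\Oo_4.
\]
Hence $\dd x_0=3\,\dd\mu+\Oo_4$ and $\dd u=\dd\nu+\Oo_3$. By the choice of $c_1$, the second relation integrates to
\begin{equation}\label{eq:u}
u=\nu+\tau+\Oo_3.
\end{equation}

\emph{Step 3: integration.} Put $\xi_0=\nu^3+\frac32\tau\nu^2+\frac32\mu^2$. Substituting the results of Step 2 into \eqref{eq:Theta01} gives
\[
\Theta_0=-3\kappa\,\dd\xi_0+\Oo_7,\qquad\Theta_1=9\kappa\,\dd(\mu\nu)+\Oo_6.
\]
Express $\dd h$ and $\dd\log t$ through $\Theta_0$ and $\Theta_1$. At the center, the coefficient of $\Theta_1$ in $\dd h$ is negative. So there is a constant $c_3=\Oo(\epsilon')$ for which the coefficient of $\Theta_1$ in $\dd\log t-c_3\,\dd h$ vanishes at the center, and is therefore $\Oo_2$. The coefficient of $\Theta_0$ in this form is negative. Since $\kappa<0$, we obtain
\[
\dd h=c_2\,\dd(\mu\nu)+\Oo_6,\qquad\dd\log t-c_3\,\dd h=-c_4\,\dd\xi_0+\Oo_7,\qquad c_2,c_4>0.
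\]
Let $h_*(\beta)$ and $t_*(\beta)$ be the values of $h$ and $t$ on $\mc C$. Put $T=t_*(\beta)\,\ee^{c_3(h-h_*(\beta))}$, and define $\eta$ and $\xi$ by \eqref{eq:fields}. Integrating from $\mc C$ at fixed $\tau$ gives $\eta=\mu\nu+\Oo_6$ and $\xi=c_4\xi_0+\Oo_7$. Both functions lie in $(\mu,\nu)^2$, because the forms \eqref{eq:Theta01} vanish on $\mc C$.

By \eqref{eq:slope} and \eqref{eq:u},
\[
y_\zeta-k_0x_\zeta=3\kappa\big(\zeta^3-(2\nu+\tau)\zeta+\mu\big)+\Oo_4.
\]
Together with \eqref{eq:CFU} and \eqref{eq:u}, this proves (b).

\emph{Step 4: normalization.} Multiply each of $\zeta,\tau,\nu,\mu$ by $c_4^{1/6}$ raised to its weight. This makes $c_4=1$ and changes only the constants $c_1,c_2,c,c'$. Next write $\eta=e_1\mu\nu+e_2\mu^2+e_3\nu^2$ with holomorphic $e_j$, where $e_1(0)=1$ and $e_3(0)=0$. Let $e_0$ solve $e_0^2-e_1e_0+e_2e_3=0$ with $e_0(0)=1$. Then
\[
\eta=(\mu+e_3\nu/e_0)(e_0\nu+e_2\mu).
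\]
The two factors are $\mu+\Oo_4$ and $\nu+\Oo_3$, and they generate the ideal $(\mu,\nu)$. Taking them as new coordinates gives \eqref{eq:normal} and preserves (b).

Each operation used above is continuous under uniform convergence of holomorphic functions, which gives the last assertion.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:exponents}}\label{sec:proofs}

With $T$ as in Proposition \ref{prop:normal}, and in view of \eqref{eq:N-ising}, we set
\[
\Omega(\beta,h):=\log\frac{4(\ee^{3\beta}-\ee^{-\beta})^2}{T(\beta,h)}.
\]
The argument has three parts.
\begin{enumerate}[(a)]
\item We combine Proposition \ref{prop:normal} with Corollary \ref{cor:cusp} to find the singular part of $D^3\mc F_g$.
\item We extract coefficients and show that the leading term does not vanish, which proves Theorem \ref{thm:main}.
\item We locate the radius of convergence of $\mc F_0$ away from the critical point, which proves Theorem \ref{thm:exponents}.
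\end{enumerate}

\subsection{Singular structure of the generating functions}
In \eqref{eq:normal}, substitute $\xi=\delta^6$ and $(\tau,\eta,\mu,\nu)=(\delta^2\hat\tau,\delta^5\hat\eta,\delta^3\hat\mu,\delta^2\hat\nu)$. The equations become
\[
\hat\mu\hat\nu=\hat\eta,\qquad\hat\nu^3+\tfrac32\hat\tau\hat\nu^2+\tfrac32\hat\mu^2+\Oo(\delta)=1.
\]
They have a unique holomorphic solution near $(\hat\mu,\hat\nu)=(0,1)$ when $|\delta|,|\hat\tau|,|\hat\eta|\le\delta_0$. We choose $\delta_0$, independent of $g$ and $\phi$, so small that the rescaled curve stays regular.

For $\phi=0$, $\tau=\eta=0$ and $\delta>0$, this solution is the physical branch, by Lemma \ref{lem:local}(c). Consider the compact set obtained from the disc $|t|\le t_c$ by removing the points with $|\log(t/t_c)|<\delta_0^6/2$. Let $\epsilon$ be small and let $(\beta,h)$ be near $(\beta_c,h_c)$. By Lemma \ref{lem:global}(a) and the implicit function theorem, the physical branch is holomorphic on a fixed neighborhood of this set. By local uniqueness, it agrees with the solution above near $\delta=\delta_0$, and hence continues as that solution.

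On this neighborhood $D^3\mc F_g$ is holomorphic and bounded. Near $t=0$ this follows from the convergence of the series, and elsewhere from Proposition \ref{prop:schemes}. Near the critical point, Proposition \ref{prop:normal}(b) and Corollary \ref{cor:cusp} with $\ell=3$ give
\begin{equation}\label{eq:singular}
D^3\mc F_g=AB^g\,G_g(\xi,\tau,\eta)+\Oo\big(|\xi|^{-(14g+3)/6}\big),
\end{equation}
uniformly in the region
\begin{equation}\label{eq:region}
|\xi|\le\delta_0^6,\qquad|\arg\xi|<\pi,\qquad|\tau|\le\delta_0|\xi|^{1/3},\qquad|\eta|\le\delta_0|\xi|^{5/6}.
\end{equation}

By \eqref{eq:AB}, $B>0$, and $A$ is real and tends to its value for $\phi=0$ as $\epsilon\to0$. That value is positive: $G_0(\xi,0,0)=\frac13\xi^{-2/3}$, and by Lemma \ref{lem:global}(b) the positive function $D^3\mc F_0$ has exactly this order. Thus $A>0$ for small $\epsilon$.

\subsection{Proof of Theorem \ref{thm:main}}
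Replace $(\tau,\eta)$ in \eqref{eq:fields} by $(\tau V^{-1/3},\eta V^{-5/6})$, with $(\tau,\eta)$ in a compact set. Cauchy's formula reads
\[
V^3\,[t^V]\mc F_g=\frac{T^{-V}}{2\pi\ii}\int\ee^{V\xi}\,D^3\mc F_g\,\dd\xi.
\]
For $K$ large and $\vartheta>0$ small, we deform the contour into three pieces: the arc $|\xi|=K/V$, $|\arg\xi|\le\pi/2+\vartheta$; the two rays from its ends out to $|\xi|=\delta_0^6$; and the vertical segments from there to $\operatorname{Im}\xi=\pm\pi$.

The vertical segments contribute an exponentially small amount. The arc and the rays lie in \eqref{eq:region}. We insert \eqref{eq:singular}, rescale $\xi$ by $V$, and use the homogeneity of $G_g$ and \eqref{eq:Psi}. The result is
\[
V^3\,[t^V]\mc F_g=T^{-V}V^{(7g-1)/3}\big[AB^g\,\Psi_g(\tau,\eta)+\Oo(V^{-1/6})\big].
\]
By \eqref{eq:N-ising}, this is \eqref{eq:main}.

It remains to prove that $\Psi_g(0,0)>0$. For real $h$, the function $\ee^{-V\Omega}\mc N_g(V;\beta_c,h)$ is nonnegative and log-convex in $h$, because $\Omega$ is affine in $h$. Passing to the limit gives
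\[
\Psi_g(0,\eta)\ge0,\qquad\Psi_g(0,\eta)^2\le\Psi_g(0,0)\,\Psi_g(0,2\eta)\qquad(\eta\text{ real}).
\]
Suppose that $\Psi_g(0,0)=0$. Then $\Psi_g(0,\cdot)\equiv0$, so every $G_{g,0,j}$ vanishes by \eqref{eq:Psi}. By analytic continuation, $\mathsf G_g(X,Y)=0$ for every regular curve \eqref{eq:limitcurve} with $\tau=0$.

Now take $\nu=1$ and $\mu=1-\delta^2$, and let $\delta\to0$. The ramification point $z=-1$ stays regular. At $z=1$ we have $Y'=-\delta^2$, and at $\delta=0$ the ratio
\[
\frac{Y'}{X'}=\frac{z^2+z-1}{3(z+1)}
\]
has nonzero derivative there. So $z=1$ is a cusp of type $(z^2,z^3-3z)$. By Lemma \ref{lem:cusp}, $\delta^{10g+2}\,\mathsf G_g(X,Y)$ tends to a nonzero multiple of $\gamma_g$. This contradicts \eqref{eq:gamma}. \qed

\subsection{Proof of Theorem \ref{thm:exponents}}
\emph{Existence of the limit.} Take two rooted planar maps, cut their root edges, and reconnect the four half-edges to form one rooted planar map. For given sizes this operation is injective, and it changes the total energy by a bounded amount. The weighted numbers of rooted planar maps are thus supermultiplicative up to a constant, and $f$ exists by Fekete's lemma. If $T\ee^{-\xi_c}$ is the radius of convergence of $\mc F_0$, then $f=\Omega+\xi_c$. By Pringsheim's theorem, this radius is the first singularity of $D^2\mc F_0$ on the positive axis.

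\emph{The first singularity.} Fix a small $\nu_1>0$, independent of $\phi$, and decrease $\epsilon$ accordingly. Let $\tau$ and $\eta$ be real and sufficiently small. As $t$ increases from $0$, the physical branch reaches the point $\nu=\nu_1$, $\mu=\eta/\nu_1$ without meeting a singularity. We follow the curve $\mu\nu=\eta$ from there as $\nu$ decreases.

Put $m=\mu/\nu=\eta/\nu^2$, a variable of weight $1$. Along the curve, $\dd/\dd\nu=\partial_\nu-m\,\partial_\mu$. Since $\xi\in(\mu,\nu)^2$, its first derivatives in $\mu$ and $\nu$ are divisible by $\nu$ after the substitution $\mu=m\nu$. So by \eqref{eq:normal},
\begin{equation}\label{eq:slopes}
\frac{\dd\xi}{\dd\nu}=3\nu\,(\nu+\tau-m^2+\Oo_3),\qquad\frac{\partial_\mu\xi}\nu=3m+\Oo_2,
\end{equation}
where the remainders are holomorphic in $(\tau,\nu,m)$. By the implicit function theorem, the bracket in \eqref{eq:slopes} is a positive multiple of $\nu-N(\tau,m)$, where $N=m^2-\tau+\Oo_3$.

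As long as $\nu>\max(0,N)$, the variable $t$ increases and the branch is analytic in $t$. During this time $m$ stays small, because $N<\nu\le\nu_1$. If $\eta\ne0$, then $m=\eta/\nu^2$ forces the inequality to fail first at a point with $\nu=N>0$. If $\eta=0$, then $m=0$, and it fails at $\nu=\max(0,N(\tau,0))$. In both cases $\dd\xi/\dd\nu=0$ at the endpoint.

By Proposition \ref{prop:schemes}, $D^2\mc F_0$ is holomorphic on $\mc M$. On the line $\tau=\mu=0$, formula \eqref{eq:singular} shows that its $\nu$-derivative at the center equals $-A$. Since $m$ is small, its derivative along our curve stays away from zero. Hence $D^3\mc F_0$ is unbounded at the endpoint, and the endpoint is the first singularity.

\emph{The equation of state.} We have shown that, off the half-line $\{\eta=0,\ \tau\ge0\}$,
\begin{equation}\label{eq:state}
\eta=m\,N(\tau,m)^2,\qquad N(\tau,m)>0,\qquad\xi_c=\xi\big|_{\nu=N,\ \mu=mN}.
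\end{equation}
Where $N>0$ we have $|\tau|\le2(N+m^2)$, and therefore
\[
\frac{\partial\eta}{\partial m}=N\big(N+4m^2+\Oo(|m\tau|+|m|^3)\big)>0.
\]
The function $N$ is convex in $m$. Among small $m$, the set $\{N\le0\}$ is empty for $\tau<0$, equals $\{0\}$ for $\tau=0$, and is an interval $[m_-,m_+]$ with $m_\pm\sim\pm\sqrt\tau$ for $\tau>0$. So \eqref{eq:state} determines $m$ and $\xi_c$ as real analytic functions of $(\tau,\eta)$ off the half-line.

Since $\xi_c$ is a critical value of $\xi$ along the curve $\mu\nu=\eta$, we may differentiate it in $\eta$ with $\nu$ held fixed. By \eqref{eq:slopes},
\begin{equation}\label{eq:magnetization}
c_2(\mathfrak m-\partial_h\Omega)=\partial_\eta\xi_c=3m+\Oo_2,
\end{equation}
where the remainder is now holomorphic in $(\tau,m)$.

The four exponents can now be read off. At $\eta=0$ we have $\xi_c=0$ for $\tau\ge0$, and $\xi_c=\frac12\tau^3+\Oo(\tau^4)$ for $\tau<0$, which is (a). For $\tau>0$ we have $m\to m_\pm$ as $\eta\to\pm0$, so \eqref{eq:magnetization} gives (b). For $\tau<0$ and $\eta=0$ we have $\partial m/\partial\eta=N^{-2}\sim\tau^{-2}$, which gives (c). For $\tau=0$ we have $\eta\sim m^5$, which gives (d). \qed

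\appendix

\section{Proof of Lemmas \ref{lem:global} and \ref{lem:local}}\label{app}

Let $\phi=0$, so that $y=R/v+P_+v-t_4v^3$ with $P_+=a-3t_4x_1$. Put $P_-=x_1/R$ and $\rho=3tR$. For $t\ne0$, the equations \eqref{eq:planar} give $x_3=-t_-R^3$ and the system of \cite{BK},
\begin{equation}\label{eq:BK}
P_++\ee^h\rho P_-=a,\qquad P_-+\ee^{-h}\rho P_+=a,\qquad3t=\rho P_+P_--\rho+\tfrac13\rho^3.
\end{equation}
With $\lambda=v^2/R$,
\begin{equation}\label{eq:xy0}
x'=\frac{\lambda^2-P_-\lambda+\ee^{-h}\rho}{\lambda^2},\qquad y'=-\frac{\ee^h\rho\lambda^2-P_+\lambda+1}\lambda,
\end{equation}
and \eqref{eq:Theta} becomes
\begin{equation}\label{eq:Theta0}
\Theta=-\frac{R^2}v\Big[(\lambda^2+2P_-\lambda)\,\dd t_4+(\lambda^{-2}+2P_+\lambda^{-1})\,\dd t_-\Big].
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:global}]
For $a=4$ and $h=0$, we have $P_\pm=P:=4/(1+\rho)$ and
\[
3t(\rho)=\frac{16\rho}{(1+\rho)^2}-\rho+\frac{\rho^3}3,\qquad3t'(\rho)=\frac{(1-\rho)\big(16-(1+\rho)^4\big)}{(1+\rho)^3}.
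\]
For $\rho\ne-1$ on the unit circle, with $c=\operatorname{Re}\rho$,
\[
\operatorname{Re}3t(\rho)-\frac{10}3=\frac{(1-c)^2(4c^2+12c+14)}{3(1+c)}\ge0,
\]
while $t(\rho)$ has a pole at $\rho=-1$. So the number of solutions of $t(\rho)=t$ in $|\rho|<1$ is constant on the half-plane $\operatorname{Re}t<t_c$. At $t=0$ this number is $1$, because $|16/(1+\rho)^2|>4$ in the disc. The physical branch is this solution.

The Jacobian of \eqref{eq:BK} in $(P_+,P_-,\rho)$ is $\pm3(1-\rho^2)t'(\rho)\ne0$. At $t=0$ the solution is the nondegenerate one noted after \eqref{eq:planar}. Since $|P|>2$ and $|\rho|<1$, the numerator of $x'$ has distinct roots. A common root with the numerator of $y'$ would satisfy $(1-\rho)(\lambda^2-1)=0$, and hence $|P|=|1+\rho|<2$, which is impossible. This proves (a).

As $t\uparrow t_c$ we have $\rho\uparrow1$, $P\to2$ and $R\to3/10$, with $t_c-t\sim\frac49(1-\rho)^3$. In the limit $x'=(1-\lambda^{-1})^2$. By the spin-flip symmetry, $D\mc F_0=\frac12tW^{(0)}_4$. From \eqref{eq:Theta0} and the formula for $\dd W_d^{(0)}$ in the proof of Lemma \ref{lem:variation},
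\[
\partial_tW^{(0)}_4=R^4\big(9P^4-12\rho P^2+8P^2+\tfrac23\rho^2+1\big).
\]
With $R=\rho/(3t(\rho))$, the derivative of the right side at $\rho=1$ is $200R^4\ne0$. So $D^3\mc F_0$ has the order of $\dd\rho/\dd t$, which is $(t_c-t)^{-2/3}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
At $o$ we have $\rho=1$ and $P_\pm=2$. The system \eqref{eq:BK} has nonzero Jacobian in $(h,a,t)$ there, so $(P_+,P_-,\rho)$ are coordinates on $\mc M$. By \eqref{eq:xy0}, $y'/x'=-\lambda$ at $o$. Since $\zeta$ increases with $v$, this gives (a).

For (b) and (c), let $\dd$ denote the full differential on $\mc M$ at $o$. The first two equations of \eqref{eq:BK} give
\[
\dd h=0,\qquad\dd a=\dd P_++\dd P_-+2\,\dd\rho.
\]
The function $u$ is a positive multiple of the discriminant $P_-^2-4\ee^{-h}\rho$. So $\dd u$ is a positive multiple of $\dd P_--\dd\rho$. The remainder of the numerator of $y'$ modulo that of $x'$ is
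\[
(\ee^h\rho P_--P_+)\lambda+1-\rho^2,
\]
and modulo $x'$ it equals $b_0+b_1\zeta$ times an invertible function. Hence $\dd b_0$ is a nonzero multiple of $\dd P_+-\dd P_-$, and $\dd b_0,\dd b_1$ span the same space as $\dd P_+-\dd P_-$ and $\dd\rho$. On their common kernel, $\dd a$ and $\dd u$ are both positive multiples of $\dd P_-$. This proves (b). On the physical branch, $P_+=P_-$ and $P_-^2>4\rho$, which proves (c).

Finally, at $o$ the bracket in \eqref{eq:Theta0} equals $10\,\dd t+12t_c(\lambda-1)\,\dd h$ modulo $(\lambda-1)^2$. This proves (d).
\end{proof}

\end{document}
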